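# Correlation functions at long distance: the XXX spin chain in a magnetic field

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Luttinger liquid asymptotics of the zero-temperature spin-spin correlation functions of the antiferromagnetic XXX chain of spin 1/2, for every magnetic field strictly between zero and saturation. We obtain the exact exponents, in terms of the dressed charge, and the exact amplitudes, which we show to be non-zero. The remainder is smaller than the leading term by one power of the distance, up to logarithms. The result holds at equal times, at imaginary times, and at real times in a space-like cone. We use neither the string hypothesis nor any assumption on the convergence of a series. We first show that the low-energy states produced by a local spin operator have real Bethe roots, up to an exponentially small weight. We then estimate their form factors uniformly and sum them. We finally transfer the result to the infinite chain by means of a polynomial bound on the finite-size corrections of the elementary blocks.

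## 1 Introduction

In this paper we determine the long-distance behavior of the ground state spin-spin correlation functions of the XXX Heisenberg chain in a magnetic field. At equal times, and for any field strictly between zero and saturation, we prove that

$$\langle\sigma^+_m\sigma^-_0\rangle=\frac{(-1)^m\mathcal A}{m^{1/(2\mathcal Z^2)}}\Big(1+O\Big(\frac{\log^Cm}{m}\Big)\Big),\tag{1.1}$$

$$\langle\sigma^z_m\sigma^z_0\rangle=\langle\sigma^z_0\rangle^2+\frac{2\mathcal B\cos 2k_Fm}{m^{2\mathcal Z^2}}-\frac{2\mathcal Z^2}{\pi^2m^2}+O\Big(\frac{\log^Cm}{m^{2\mathcal Z^2+1}}\Big).\tag{1.2}$$

Here $k_F$ is the Fermi momentum and $\mathcal Z$ is the dressed charge at the Fermi point, with $1/2<\mathcal Z^2<1$. The amplitudes $\mathcal A,\mathcal B$ are positive and are the limits of two rescaled form factors. The full statement, with time dependence, is Theorem 7.1.

The elementary blocks of the correlation functions of this chain are known as multiple integrals. They were obtained by $q$-vertex operators [1], by the algebraic Bethe Ansatz, which allows for a magnetic field [2], and by Separation of Variables in the work of Niccoli, Pei and Terras [3]. The number of integrals grows with the distance, so these representations do not show how the correlations decay.

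The form of (1.1)–(1.2) was predicted by bosonization and conformal field theory [4, 5, 6], and deriving it from the microscopic model has been one of the main aims of the exact approach. Kitanine, Kozlowski, Maillet, Slavnov and Terras obtained (1.2) from a series of multiple integrals [7]. They also computed the large-size behavior of the particle-hole form factors [8], and recovered both formulas by summing those located at the Fermi points [9]. These derivations and their later developments [10] assume either the convergence of a series or the localization of the form factor sum. Proofs are known for free fermions [11] and, by renormalization, for weak interactions [12]. At zero field, probabilistic methods have recently given the Gaussian fluctuations of the six-vertex model [13], critical exponents of the related random-cluster model [14], and polynomial bounds on the spin correlations [15]. To our knowledge, no proof of (1.1) or (1.2) was available.

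Our method follows the scheme of [9] and removes its assumptions in four steps.

1. We exclude complex Bethe roots at low energy. The main tool is Jensen's formula in the domain where the dressed energy has a negative real part.
2. We estimate the form factors uniformly over all the remaining states, in which the number of particles and holes is unbounded.
3. We bound the finite-size correction to a block of $n$ sites by a power of $n$ divided by the length of the chain. It is then enough to study a chain whose length is a power of the distance.
4. We sum the form factors at complex time, where high energies are damped, and return to real time with the Lieb–Robinson bound.

We borrow the extraction of a Cauchy determinant from the form factors from [8, 18], and the summation over the Fermi points from [9]. The Gaussian filter of the last step comes from proofs of clustering in gapped systems [29].

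The paper is organized as follows. In section 2 we introduce the model and state the known results that we use. Section 3 concerns the dressed quantities, and section 4 the ground state and the low-lying states. In section 5 we study the finite chain and select the states that contribute. We compute their form factors in section 6 and prove the theorem in section 7.

## 2 The XXX chain in a magnetic field

For $N$ even and $0<h<8$, we consider

$$H=\sum_{n=1}^N\big[\vec\sigma_n\cdot\vec\sigma_{n+1}-1\big]+\frac h2\sum_{n=1}^N(1-\sigma^z_n),\qquad \vec\sigma_{n+N}=\vec\sigma_n .\tag{2.1}$$

The value $h=8$ is the saturation field. We denote the lowest energy by $E_0$. The constants $c,C>0$ depend only on $h$ and may change from line to line, and $V$ denotes a Vandermonde determinant.

Let $L_n(u)=u-i/2+i\mathbb P_n$, where $\mathbb P_n$ exchanges site $n$ with an auxiliary space $\mathbb C^2$. We set

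$$T(u)=L_N(u)\cdots L_1(u)=\begin{pmatrix}A(u)&B(u)\\C(u)&D(u)\end{pmatrix},\qquad \mathcal T(u)=\operatorname{tr}T(u),$$

and $a(u)=(u+i/2)^N$, $d(u)=(u-i/2)^N$. One has $A(u)^\dagger=D(\bar u)$ and $B(u)^\dagger=-C(\bar u)$. The operator $i^{-N}\mathcal T(i/2)$ is the translation by one site, and the first sum in (2.1) equals $2i(\mathcal T^{-1}\mathcal T')(i/2)-2N$. A $2\times2$ matrix $O$ acting at site $n$ is reconstructed as [2]

$$O_n=\mathcal T(i/2)^{n-1}\operatorname{tr}[O\,T(i/2)]\,\mathcal T(i/2)^{-n}.\tag{2.2}$$

**The spectrum.** By [16], $\mathcal T$ has simple spectrum on the highest weight vectors with $M'$ down spins. Each eigenvalue can be written as

$$\tau_\mu=\tau^+_\mu+\tau^-_\mu,\qquad \tau_\mu^+(u)=a(u)\frac{Q_\mu(u-i)}{Q_\mu(u)},\qquad \tau_\mu^-(u)=d(u)\frac{Q_\mu(u+i)}{Q_\mu(u)},\tag{2.3}$$

for a unique polynomial $Q_\mu(u)=\prod_{k=1}^{M'}(u-\mu_k)$. By uniqueness, $Q_\mu$ has real coefficients. We set $\mathfrak a_\mu=\tau^-_\mu/\tau^+_\mu$ and $\nu_\mu=\frac1N\sum_k\delta_{\mu_k}$. The energy is

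$$E_\mu=\sum_k\varepsilon_0(\mu_k),\qquad \varepsilon_0=h-4\pi K_{1/2},\qquad K_y(x)=\frac{y}{\pi(x^2+y^2)} .$$

A pair of roots $\pm i/2$ contributes the value at $z=i/2$ of the regular function $\varepsilon_0(z)+\varepsilon_0(z-i)$.

By an *eigenstate* we mean an element of the orthonormal basis formed by these vectors and their $su(2)$ descendants. Each lowering of the total spin costs an energy $h$, so every eigenstate with $E<E_0+h$ is of highest weight.

**Scalar products.** Let $|z\rangle=\prod_kB(z_k)|0\rangle$ and $\langle\mu|=\langle0|\prod_kC(\mu_k)$, where $|0\rangle$ has all spins up. Suppose that the $\mu_k$ are distinct, close to the real axis, and satisfy $\kappa\,\mathfrak a_\mu(\mu_k)=-1$. Then $\langle\mu|$ is an eigenvector of $A(u)+\kappa D(u)$ with eigenvalue $\tau^+_\mu+\kappa\tau^-_\mu$. Slavnov's formula [17] reads

$$\langle\mu|z\rangle=\pm\frac{\prod_kd(\mu_k)\,a(z_k)\,Q_\mu(z_k-i)}{V(\mu)V(z)}\,\det_{j,k}\mathcal M_{z_k}(g_j),\tag{2.4}$$

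where the sign depends only on $M'$, $g_j(u)=(u-\mu_j)^{-1}$, and

$$\mathcal M_z(g)=g(z)-g(z-i)+\kappa\,\mathfrak a_\mu(z)\,[g(z)-g(z+i)].$$

We define the counting function by

$$2\pi\xi_\mu(x)=p(x)-\frac1N\sum_k\theta(x-\mu_k),\qquad p(x)=2\arctan2x,\quad\theta(x)=2\arctan x,$$

so that $\mathfrak a_\mu=(-1)^{M'}e^{2\pi iN\xi_\mu}$. At $z=\mu$ the matrix in (2.4) becomes the Gaudin matrix

$$\mathcal N_{jk}=-2\pi i\,\big[N\xi'_\mu(\mu_k)\,\delta_{jk}+K_1(\mu_j-\mu_k)\big].\tag{2.5}$$

## 3 The dressed quantities

Let $I=[-q,q]$. For a function $f$ on $\mathbb R$ we write $f_{\rm in}=f\mathbf 1_I$ and $f_{\rm out}=f-f_{\rm in}$. The kernel $K_1$ is positive definite, so the equations

$$\rho+K_1*\rho_{\rm in}=K_{1/2},\qquad Z+K_1*Z_{\rm in}=1,\qquad \phi+K_1*\phi_{\rm in}=\frac{\theta(\cdot-q)+\theta(\cdot+q)}{4\pi}\tag{3.1}$$

have unique solutions. The dressed energy $\varepsilon=hZ-4\pi\rho$ satisfies $\varepsilon+K_1*\varepsilon_{\rm in}=\varepsilon_0$. As usual [19], the Fermi point $q\in(0,\infty)$ is fixed by $\varepsilon(q)=0$. We set

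$$D=\int_I\rho,\quad k_F=\pi D,\quad \mathcal Z=Z(q),\quad v=\frac{\varepsilon'(q)}{2\pi\rho(q)},\quad e_0=\int_I\varepsilon K_{1/2}.$$

The next properties are classical; see [23] for the identity in (iii).

**Proposition 3.1.** *On the real line:*

*(i) $\rho>0$, $0<D<\frac12$, and $|\phi|<Z-\frac12<\frac12$;*

*(ii) $\varepsilon<h$, and $\varepsilon'>0$ on $(0,\infty)$;*

*(iii) $\frac12+\phi(q)=\frac1{2\mathcal Z}$, and hence $\frac12<\mathcal Z^2<1$.*

*Proof.* Let $\varsigma(x)=1/(2\cosh\pi x)$ and $R=K_{1/2}*\varsigma$. The function $R$ is positive, even, decreasing on $\mathbb R_+$ and of integral $1/2$, and $(1+K_1*)^{-1}=1-R*$. Therefore

$$\rho=\varsigma+R*\rho_{\rm out},\qquad Z=\tfrac12+R*Z_{\rm out},$$
$$\phi=R*(\phi+\tfrac12\operatorname{sgn})_{\rm out},\qquad \varepsilon'=-4\pi\varsigma'+R*\varepsilon'_{\rm out}.$$

Iteration gives $\rho>0$ and $|\phi|<Z-\frac12$. It also gives the sign of $\varepsilon'$, because $R(x-y)>R(x+y)$ for $x,y>0$. Then (3.1) gives $Z<1$ and $2D+\int\rho_{\rm out}=1$, and $\varepsilon<h$ follows.

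For (iii), we differentiate the equation for the odd function $\phi$:

$$\phi'+K_1*\phi'_{\rm in}=\big(\tfrac12+\phi(q)\big)\big[K_1(\cdot-q)+K_1(\cdot+q)\big].$$

Integrating against $Z$ on $I$, we get $2\phi(q)=(1+2\phi(q))(1-\mathcal Z)$. This is the identity, and (i) then gives $1/(2\mathcal Z)<\mathcal Z$. ∎

The integral equations extend $\varepsilon$ and $\rho$ to the complex plane, with poles at $\pm i/2$ and cuts along $I\pm i$. We set $e=\operatorname{Re}\varepsilon$, taking the mean of the two boundary values on the cuts. The analogous function for the XXZ chain was studied in [24]. In the upper half-plane we also set

$$G(z,w)=\log\Big|\frac{z-\bar w}{z-w}\Big|,\qquad \mathfrak g(z)=G(z,i/2),\qquad f_0(z)=-\mathfrak g(z)+\int_IG(z,x+i)\rho(x)\,dx .$$

The function $f_0$ will be the limit of $\frac1N\log|\mathfrak a|$ for the ground state.

**Proposition 3.2.** *(i) One has $e(z)\ge h/2$ for $|\operatorname{Im}z|\ge\frac12$, $z\neq\pm\frac i2$, and $e(z)+e(z-i)\ge h$ for $0<\operatorname{Im}z<1$.*

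*(ii) On each bounded subset of the upper half-plane, $f_0\le-c\,\mathfrak g$ for some $c>0$.*

*Proof.* Let $\Xi(z)$ equal $\varepsilon(z)$ for $\operatorname{Im}z>1$, $\varepsilon(z)+\varepsilon(z-i)$ for $0<\operatorname{Im}z<1$, and $\varepsilon(z-i)$ for $\operatorname{Im}z<0$. This function is bounded and tends to $h$ at $i\infty$. Its upward jumps across $\mathbb R$ and $\mathbb R+i$ are $\varepsilon_{\rm out}$ and $-\varepsilon_{\rm out}$. By Liouville's theorem, $\Xi(z)=h+\int K_{1/2}(z-i/2-x)\,\varepsilon_{\rm out}(x)\,dx$. Hence

$$\operatorname{Re}\Xi(x+iy)=h+\tfrac12\big[(K_y+K_{1-y})*\varepsilon_{\rm out}\big](x).$$

Since $0\le\varepsilon_{\rm out}\le h$, this is at least $h$ for $0<y<1$ and at least $h/2$ for $y>1$.

It remains to treat the strip $\frac12\le y<1$. On its lower side $e=\frac12\operatorname{Re}\Xi\ge h/2$. On its upper side $e\ge h+\frac12\varepsilon_{\rm out}-\varepsilon\ge h/2$. The polar part of $e$ at $i/2$ is $2(y-\frac12)/|z-i/2|^2$, which is non-negative in the strip. The minimum principle gives (i).

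The same argument applied to $\rho$ gives $\operatorname{Re}\rho=\frac12(K_y-K_{y-1})*\rho_{\rm out}$ for $y>1$. Since $\partial_yf_0=-2\pi\operatorname{Re}\rho$, we obtain

$$f_0(z)=-\int\rho_{\rm out}(x)\log\Big|\frac{z-x}{z-x-i}\Big|\,dx<0\qquad(\operatorname{Im}z\ge1).$$

In the strip $0<y<1$, the maximum principle shows that $-f_0$ dominates the Green function of the strip with pole at $i/2$. This gives (ii). ∎

## 4 Description of the ground state and of the low-lying states

### 4.1 Particle-hole states

Let $\xi_0(x)=\int_0^x\rho$ and $X_0=\xi_0^{-1}$. We fix a thin complex neighborhood $\mathcal U$ of $[-D/2,D/2]$, with $X_0$ holomorphic and injective near its closure and $|\operatorname{Im}X_0|<1/10$. For a continuous linear form $\mathsf L$ on the Banach space $H^\infty(\mathcal U)$, consider the equation for $X\in H^\infty(\mathcal U)$

$$p(X(y))-\mathsf L\big[\theta(X(y)-X(\cdot))\big]=2\pi y .\tag{4.1}$$

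For $\mathsf L_0=\int_{-D/2}^{D/2}$ it is solved by $X_0$. The derivative with respect to $X$ at this point is

$$f\mapsto2\pi\big\{\rho(X_0)f+\mathsf L_0[K_1(X_0-X_0(\cdot))f]\big\},$$

which is invertible because $1+K_1$ is invertible on $L^2(I)$. By the implicit function theorem, (4.1) has a unique solution near $X_0$ for $\mathsf L$ in a ball around $\mathsf L_0$, and this solution is holomorphic in $\mathsf L$.

Take integers $M'$ and $\ell$, two partitions $Y_\pm$, and a complex number $\alpha$ with $|\alpha|\le1/\log N$. We set $\omega=\ell+\alpha$, $\kappa=e^{-2\pi i\omega}$ and $|Y|=|Y_+|+|Y_-|$. Let $J$ be obtained from $J_0=\{1,\dots,M'\}$ by moving the $a$-th largest element to the right by $Y_{+,a}$, and the $a$-th smallest to the left by $Y_{-,a}$. We choose

$$\mathsf L=\frac1N\sum_{k\in J}\delta_{y_k},\qquad y_k=\frac1N\Big(k-\frac{M'+1}2+\omega\Big),\qquad \mu_k=X(y_k).$$

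If $|M'-DN|+|\ell|+|Y|\le cN$, then

$$\|\mathsf L-\mathsf L_0\|\le C\,(1+|M'-DN|+|\ell|)/N,\tag{4.2}$$

so $X$ is well defined, and $X=\xi_\mu^{-1}$. The $\mu_k$, $k\in J$, are distinct and satisfy $\kappa\mathfrak a_\mu(\mu_k)=-1$. They are real for real $\alpha$, and $|\mu\rangle\ne0$ by (2.5). We call $|\mu\rangle$ a *particle-hole state*. Unless otherwise stated $\alpha=0$, and it is then an eigenstate.

### 4.2 Absence of complex roots

**Proposition 4.1.** *There is a weak neighborhood $\mathcal V$ of the measure $\rho_{\rm in}dx$ with the following property. Let $N$ be large and $1/N\le\mathcal E\le c$. Every highest weight eigenstate with $\nu_\mu\in\mathcal V$ and $E_\mu\le Ne_0+\mathcal E$ is a particle-hole state, and*

$$(M'-DN)^2+\ell^2+|Y|\le CN\mathcal E .\tag{4.3}$$

*Proof.* It suffices to consider a sequence of such states with $N\to\infty$, $\nu_\mu\to\rho_{\rm in}dx$ and $\mathcal E\to0$. We drop the index $\mu$, and define $2\pi N\xi'=\partial_x\arg\mathfrak a$ on $\mathbb R$. The equation for $\varepsilon$ gives

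$$E-Ne_0=\sum_ke(\mu_k)-N\int_I\varepsilon\,\xi',\tag{4.4}$$

where a pair $\pm i/2$ is understood as in section 2.

*An inequality for the energy.* Let $\Omega=\{|\operatorname{Im}z|<\frac12,\ e(z)<0\}$. This set is bounded, and $\Omega\cap\mathbb R=(-q,q)$. Let $\Omega_+$ and $\gamma$ be the parts of $\Omega$ and $\partial\Omega$ in the upper half-plane. The curve $\gamma$ is a finite union of analytic arcs, and it meets the line $\operatorname{Im}z=\frac12$ only at $i/2$.

We apply the residue theorem in $\Omega_+$ to $\varepsilon\,d\log(1+\mathfrak a)$, in the spirit of the non-linear integral equations of [25]. This form is regular at $i/2$, where $\mathfrak a$ vanishes to order at least $N/2$. Along $\gamma$, $\varepsilon$ is purely imaginary with increasing imaginary part. Along $I$, $d\arg(1+\mathfrak a)=\pi N\xi'dx$. Taking real parts and integrating by parts on $\gamma$, we obtain Jensen's formula:

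$$N\int_I\varepsilon\,\xi'-\frac1\pi\int_\gamma\log|1+\mathfrak a|\,|d\varepsilon|=\sum_z\operatorname{ord}_z(1+\mathfrak a)\,\hat e(z).$$

Here $\hat e$ equals $2e$ on $\Omega_+$, $e$ on $I$, and $0$ elsewhere.

By (2.3), $1+\mathfrak a(z)=\tau(z)Q(z)/[a(z)Q(z-i)]$. Since $\hat e\le0$, the zeros of $\tau$ can be dropped from an upper bound on the right-hand side. Using (4.4) and the symmetry of the roots under conjugation, we get

$$E-Ne_0\ge\sum_{\mu_k\notin\Omega}e(\mu_k)+\sum_k\hat e(\mu_k+i)-\frac1\pi\int_\gamma\log|1+\mathfrak a|\,|d\varepsilon| .$$

Call a root *inner* if $|\operatorname{Im}\mu_k|<\frac12$, and *outer* otherwise. The number $n$ of outer roots is $o(N)$. An outer pair $z,\bar z$ with $\operatorname{Im}z>0$ contributes $2e(z)+\hat e(\bar z+i)$. Since $e(\bar z+i)=e(z-i)$, this is at least $h$ by Proposition 3.2(i). The same bound holds for a pair on the cuts and for a pair $\pm i/2$. Hence

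$$E-Ne_0\ge\frac{nh}2+\sum_{\rm inner}\max(e(\mu_k),0)-\frac1\pi\int_\gamma\log|1+\mathfrak a|\,|d\varepsilon| .\tag{4.5}$$

*Estimate of the integral.* Consider the bounded set $\Omega'=\{0<\operatorname{Im}z<\frac12,\ e(z)\le h/4\}$, which contains $\gamma\setminus\{i/2\}$. Proposition 3.2(i) and the form of the pole give $\frac12-\operatorname{Im}z\ge c|z-i/2|^2$ on $\Omega'$. Therefore the functions $w\mapsto G(z,w+i)/\mathfrak g(z)$, $z\in\Omega'$, are uniformly bounded for $|\operatorname{Im}w|<\frac12$. They are also equicontinuous near $I$. By weak convergence and Proposition 3.2(ii),

$$-N\mathfrak g(z)+\sum_{\rm inner}G(z,\mu_k+i)=N\big[f_0(z)+o(1)\,\mathfrak g(z)\big]\le-2cN\mathfrak g(z)\quad\text{on }\Omega'.\tag{4.6}$$

To obtain $\log|\mathfrak a|$, one adds to (4.6) one term for each outer root, which is at most $b_k(z)=\log(1+2/|z-\mu_k-i|)$. It follows that

$$\log|1+\mathfrak a|\le e^{-cN\mathfrak g}+\sum_{\rm outer}\max\Big(b_k-\frac{cN}n\mathfrak g,\,0\Big)\le e^{-cN\mathfrak g}+2\sum_{\rm outer}e^{b_k/2}\,e^{-cN\mathfrak g/(2n)} .$$

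The functions $e^{b_k/2}$ are uniformly bounded in $L^{3/2}(\gamma)$. Moreover $|\varepsilon'|\le Ce^{2\mathfrak g}$ on $\gamma$, and $N/n\to\infty$. By Hölder's inequality and dominated convergence, the integral in (4.5) is at most $(n+1)\,o(1)$.

Thus (4.5) forces $n=0$ and $e(\mu_k)\le o(1)$ for all $k$. A root in the upper half-plane would then lie in $\Omega'$ and satisfy $\mathfrak a=-1$, contrary to (4.6). So all roots are real and lie within $o(1)$ of $I$.

*Real roots.* We now have $\xi\to\xi_0$ in a complex neighborhood of $I$. In particular $\xi'>0$ near $I$, so the zeros of $1+\mathfrak a$ there are simple, and so are the roots. The set $\mathcal J=\{\xi(\mu_k)\}$ lies in the lattice $\frac1N(\mathbb Z+\frac{M'+1}2)$. The function $X=\xi^{-1}$ solves (4.1), with $\mathsf L\to\mathsf L_0$ and $X\to X_0$. It is therefore the solution constructed in section 4.1.

Let $\mathcal J^*$ be the set of lattice points in $\xi(I)$. Since $\varepsilon(\pm q)=0$, the last term of (4.4) equals its Riemann sum over $\mathcal J^*$ up to $O(1/N)$. Hence

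$$E-Ne_0=\sum_{y\in\mathcal J\triangle\mathcal J^*}|\varepsilon(X(y))|+O(1/N).\tag{4.7}$$

The distances from the points of $\mathcal J\triangle\mathcal J^*$ to the nearest end of $\xi(I)$ thus add up to $O(\mathcal E)$. Let $n_\pm$ be the excess of $\mathcal J$ over $\mathcal J^*$ at each end. Then $n_\pm^2\le CN\mathcal E$, and $\mathcal J$ is obtained from a block of consecutive points by two partitions with $|Y|\le CN\mathcal E$.

Finally, let $\bar n=1+|n_+|+|n_-|$. A Riemann sum shows that $\xi$ satisfies the linear equation $2\pi\xi=p-\theta*\xi'_{\rm in}$ up to $O(\bar n/N)$ in $C^1$ norm. Therefore $\xi=\xi_0+O(\bar n/N)$. The ends of the block are $(\ell\pm M'/2)/N=\xi(\pm q)+O(\bar n/N)$. This gives $|\ell|+|M'-DN|\le C\bar n$, and (4.3) follows. ∎

### 4.3 The ground state and the shift function

We use the following known result [20, 21, 22]. The lowest state with $M\le N/2$ down spins is a Bethe vector $|\lambda\rangle$ with real roots, and $N\xi_\lambda(\lambda_j)=j-\frac{M+1}2$. If $M/N$ converges, then $\nu_\lambda$ converges weakly to the solution $\rho_{q'}$ of the first equation (3.1) on an interval $[-q',q']$, $0\le q'\le\infty$, restricted to this interval.

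By (4.4), the energy per site then tends to $e_0+\int\varepsilon\rho_{q'}(\mathbf 1_{[-q',q']}-\mathbf 1_I)$, which exceeds $e_0$ unless $q'=q$. On the other hand, (4.2) and (4.7) for the state with $M'=\lfloor DN\rfloor$ and $\ell=|Y|=0$ give $E_0\le Ne_0+C/N$. So Proposition 4.1 applies, with $\mathcal E=C/N$, to any ground state $|\lambda\rangle$ of $H$ with a definite number $M$ of down spins. It gives

$$M=DN+O(1),\qquad \xi_\lambda=\xi_0+O(1/N),\qquad E_0=Ne_0+O(1/N).\tag{4.8}$$

From now on we assume $N^{-1/2}\le\mathcal E\le N^{-1/100}$, and we write $M'=M+s$. We call a particle-hole state *low-lying* if $|s|\le1$ and $\ell^2+|Y|\le C_1N\mathcal E$. The constant $C_1$ is chosen so that (4.3) gives this bound when $E_\mu\le E_0+\mathcal E$.

The momentum of such a state relative to the ground state is

$$P=\pi s+\frac{2\pi}N\big(\ell M'+|Y_+|-|Y_-|\big).\tag{4.9}$$

For bounded $\ell$, the slope of $\varepsilon\circ X$ near the two ends is $\pm2\pi v+O(\mathcal E)$, so (4.7) gives

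$$E_\mu-E_0=\frac{2\pi v}N|Y|+O(\mathcal E^2).\tag{4.10}$$

We now allow $\alpha\ne0$, and define

$$F=N(\xi_\lambda-\xi_\mu)+\omega-\frac s2,\qquad \psi=\frac{Q_\mu}{Q_\lambda},\qquad \Delta(g)=\sum_{k\in J}g(\mu_k)-\sum_{j=1}^Mg(\lambda_j).$$

In the coordinate $\eta=N\xi_\lambda+\frac{M+1}2$, and with $F_k=F(\mu_k)$, we have

$$\eta(\lambda_j)=j,\qquad \eta(\mu_k)=k+F_k,\qquad \kappa\,\frac{\psi(x+i)}{\psi(x-i)}=e^{-2\pi iF(x)} .\tag{4.11}$$

**Proposition 4.2.** *Let $F_{\omega,s}=\omega Z+s(\phi-\frac12)$. Uniformly over the low-lying states, $F=F_{\omega,s}+O(\mathcal E)$ in a complex neighborhood of $I$, and*

$$\Delta(g)=s\,g(q)+\int_Ig'F_{\omega,s}+O(\mathcal E\|g\|).\tag{4.12}$$

*Here $\|g\|$ is the supremum of the holomorphic function $g$ on any fixed neighborhood of $I$. If $\alpha=0$, one may instead take $g\in C^2$ and $\|g\|=\|g'\|_\infty+\|g''\|_1$ on a real neighborhood of $I$.*

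*Proof.* By (4.2), $F=O(1+|\ell|)$. Replacing $J$ by $J_0$ changes $\Delta(g)$ by $O(\|g\|\,|Y|/N)$. We then pair $\mu_j$ with $\lambda_j$. The unpaired root gives $sg(q)+O(\mathcal E\|g\|)$. For the others, (4.11) gives

$$\mu_j-\lambda_j=\frac{F(\lambda_j)}{N\xi'_\lambda(\lambda_j)}+O\Big(\frac{1+\ell^2}{N^2}\Big).$$

Taylor's formula and a Riemann sum yield (4.12) with $F$ in place of $F_{\omega,s}$. For $g=\theta(x-\cdot)/2\pi$, this reads

$$F+K_1*F_{\rm in}=\omega-\frac s2+\frac s{2\pi}\theta(\cdot-q)+O(\mathcal E).$$

Without the remainder, the solution of this equation is $F_{\omega,s}$. ∎

By Proposition 3.1(iii), the charges at the two Fermi points, $\beta_+=F_{\omega,s}(q)+s$ and $\beta_-=-F_{\omega,s}(-q)$, are

$$\beta_\pm=\frac s{2\mathcal Z}\pm\omega\mathcal Z .\tag{4.13}$$

## 5 Finite-size correlation functions

### 5.1 Multiple sum representation

We need the structure of the multiple sums of [2, 3] at arbitrary spectral parameters.

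**Proposition 5.1.** *Let $|\lambda\rangle$ be any particle-hole state. The normalized mean value of a product of entries of $T(u_1),\dots,T(u_n)$ is a sum of at most $e^{Cn^2}$ terms*

$$\frac{\prod_{k}\tau_\lambda^{\iota_k}(u_k)}{V(u)}\sum_{j_1,\dots,j_l}\mathcal R(\lambda_{j_1},\dots,\lambda_{j_l},u)\,\det_{1\le a,b\le l}\mathsf g^{\,\iota_{k_b}}_{j_a}(u_{k_b}).\tag{5.1}$$

*Here $\iota_k=\pm$, the indices $k_1,\dots,k_l$ are distinct, and $\mathsf g^\pm(u)=\mathcal N^{-1}\big(g_j(u)-g_j(u\mp i)\big)_j$.*

*The function $\mathcal R$ does not depend on $N$. Up to a sign, it is a ratio of products of at most $Cn^2$ factors $x-x'$ or $x-x'\pm i$ in its arguments. Its denominator contains only factors $\lambda_{j_a}-\lambda_{j_b}\pm i$ and, at most once each, $u_k-\lambda_{j_a}-\iota_ki$ with $k\notin\{k_1,\dots,k_l\}$.*

*Proof.* For a set $S$, let $\bar S=S\cup\{u\}$ and

$$\mathsf a(z)=a(z)\frac{\prod_{x\in S}(z-x-i)}{\prod_{x\in\bar S\setminus z}(z-x)},\qquad \mathsf d(z)=d(z)\frac{\prod_{x\in S}(z-x+i)}{\prod_{x\in\bar S\setminus z}(z-x)} .$$

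The standard action formulas [19] are $B(u)|S\rangle=|\bar S\rangle$ and

$$A(u)|S\rangle=\sum_{z\in\bar S}\mathsf a(z)|\bar S\setminus z\rangle,\qquad D(u)|S\rangle=\sum_{z\in\bar S}\mathsf d(z)|\bar S\setminus z\rangle,$$
$$C(u)|S\rangle=\sum_{z\ne z'}\mathsf a(z)\,\mathsf d(z')\,\frac{z'-z}{z'-z+i}\,|\bar S\setminus\{z,z'\}\rangle .$$

We apply them successively. In a term with non-zero mean value, the final set $S'$ is obtained from $\lambda$ by replacing some roots $\lambda_{j_b}$ by parameters $u_{k_b}$. We then use (2.4).

The unshifted denominators combine with $V(S')$ into $V(\lambda)V(u)\prod_kQ_\lambda(u_k)$. The only missing pairs consist of a removed element and a parameter added later, and they give numerator factors of $\mathcal R$.

Each removed element $z$ gives a factor $a(z)Q_\lambda(z-i)$ or $d(z)Q_\lambda(z+i)$. This factor is multiplied by shifted factors for the parameters in $S$, and divided by those for the roots already removed. The extra denominator in the action of $C$ either cancels or is of the same type. For a removed root, the first factor cancels against the norm by the Bethe equations. For a removed parameter, it gives $\tau^\pm_\lambda(u_k)$.

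Finally, the column of a remaining parameter $u$ in (2.4), with its prefactor, is $Q_\lambda(u)\sum_\pm\tau^\pm_\lambda(u)\,[g_j(u)-g_j(u\mp i)]$. Division by $\det\mathcal N$ gives the determinant in (5.1). It vanishes for coinciding indices $j_a$, so the sums may be unrestricted. ∎

### 5.2 Rate of convergence to the thermodynamic limit

Let $\langle\cdot\rangle_{M,N}$ be the mean value in the particle-hole state with $M$ roots and $\ell=|Y|=0$. A direct estimate of (5.1) gives constants that grow faster than exponentially with the number of sites. We improve on it by using the fact that a mean value is bounded by the operator norm.

**Proposition 5.2.** *Let $O$ act on $n$ consecutive sites, with $\|O\|\le1$. Its mean value $\langle O\rangle_N$ in the ground state has a limit $\langle O\rangle$, and*

$$|\langle O\rangle_N-\langle O\rangle|\le Cn^{12}/N+Ce^{-n}.$$

*Proof.* Let $|M/N-D|\le c$. By (2.2), $\langle O\rangle_{M,N}$ is a combination of $4^n$ mean values of the above type, divided by $\prod_k\tau^+_\lambda(u_k)$ and evaluated at $u_k=i/2$. We compute this value by Cauchy's formula on the circles $|u_k-i/2|=k/(4n)$. On these circles $|\mathfrak a_\lambda|\le(\sqrt7/3)^N$, so the terms with some $\iota_k=-$ contribute at most $e^{Cn^3-cN}$.

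In the other terms, $N\mathsf g^+_j$ is the value at $y_j$ of the solution of a linear equation whose operator is, up to a constant, the derivative of (4.1). Each sum over roots is then an application of $\mathsf L$. Hence

$$\langle O\rangle_{M,N}=\Phi(\mathsf L)+O(e^{Cn^3-cN}),$$

where $\Phi$ is holomorphic and bounded by $e^{Cn^3}$ in a fixed ball around $\mathsf L_0$. In particular, $\langle O\rangle=\Phi(\mathsf L_0)$.

Set $(\mathsf x,\mathsf y)=(M/N,1/N)$. Then $\mathsf L$ is the midpoint rule of step $\mathsf y$ on $[-\mathsf x/2,\mathsf x/2]$. Its Euler–Maclaurin expansion to order $k$ is

$$\mathsf L_{\mathsf x,\mathsf y}[g]=\int_{-\mathsf x/2}^{\mathsf x/2}g+\sum_{l=1}^k\frac{B_{2l}(1/2)}{(2l)!}\,\mathsf y^{2l}\,\big[g^{(2l-1)}\big]_{-\mathsf x/2}^{\mathsf x/2},$$

with $B_{2l}$ the Bernoulli polynomials. By Cauchy's estimates, $\mathsf L_{\mathsf x,\mathsf y}$ is holomorphic and stays in the ball on a bidisc $|\mathsf x-D|\le c$, $|\mathsf y|\le c/k$. At the points $(M/N,1/N)$ of this bidisc, it differs from $\mathsf L$ by $O(e^{-k})$.

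We take $k=C'n^3$ with $C'$ large. Let $\mathsf P$ be the Taylor polynomial of $\Phi(\mathsf L_{\mathsf x,\mathsf y})$ at $(D,0)$, of degree $k$ in each variable. Consider the real rectangle $|\mathsf x-D|\le c/2$, $0\le\mathsf y\le c'/k^2$. At all points $(M/N,1/N)$ of this rectangle,

$$|\mathsf P(M/N,1/N)-\langle O\rangle_{M,N}|\le e^{-n},$$

and so $|\mathsf P|\le2$ there.

When the rectangle is rescaled to a unit square, these points are $Cc'/k^2$-dense. Markov's inequality bounds the gradient of $\mathsf P$ on the square by $Ck^2\sup|\mathsf P|$. For small $c'$, this gives $\sup|\mathsf P|\le4$. In the original variables, $|\partial_{\mathsf x}\mathsf P|\le Ck^2$ and $|\partial_{\mathsf y}\mathsf P|\le Ck^4$.

Since $\mathsf P(D,0)=\langle O\rangle$, the claim follows from (4.8) when $N\ge k^2/c'$. It is trivial otherwise. ∎

### 5.3 Selection of the contributing states

Let $\sigma$ be one of $\sigma^-_0,\sigma^z_0,\sigma^+_0$, which correspond to $s=1,0,-1$. For an eigenstate $\mu$, let $W_\mu$ be the squared modulus of the normalized matrix element of $\sigma$ from the ground state to $\mu$. Then $\sum_\mu W_\mu\le1$.

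**Proposition 5.3.** *Let $u$ range over a fixed bounded subset of the upper half-plane that stays away from $3i/2$. If $u$ is at distance at least $\mathcal E$ from $\mathbb R\cup(I+i)$, then $|\mathfrak a_\lambda(u)|\le e^{-cN\mathcal E}$ and*

$$\sum_\mu W_\mu\,\Big|\frac{\tau_\mu(u)}{\tau^+_\lambda(u)}\Big|^2\le C\,\frac{\log^2N}{\mathcal E}.\tag{5.2}$$

*Proof.* By (4.8), $\log|\mathfrak a_\lambda|=Nf_0+O(\log N)$. The first bound thus follows from Proposition 3.2(ii).

The sum $\sum_\mu W_\mu|\tau_\mu(u)|^2$ is the squared norm of $\mathcal T(u)\sigma$ applied to the normalized ground state. Since sites $0$ and $N$ coincide, we have

$$\mathcal T(u)\,\sigma=\operatorname{tr}\big[L_N(u)\,\sigma\,L_N(u)^{-1}\,T(u)\big],$$

and $L_N(u)^{-1}$ is bounded. It is therefore enough to estimate (5.1) for $n=2$ and $\{u_1,u_2\}=\{u,\bar u\}$. Each factor $\tau^\pm_\lambda$ is then at most $|\tau_\lambda^+(u)|$ in modulus.

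Let $d_j=\min(|u-\lambda_j|,|u-i-\lambda_j|)$. Then $\sum_jd_j^{-1}\le CN\log N$ and $\sum_jd_j^{-2}\le CN/\mathcal E$. The positivity of $K_1$ in (2.5) implies that $\mathcal N^{-1}$ is a diagonal matrix of order $1/N$ plus a matrix with entries $O(N^{-2})$. Hence $|\mathsf g^\pm_j|\le C(d_j^{-1}+\log N)/N$.

After division by $|\tau_\lambda^+(u)|^2$, the terms with $l=0$ or $l=2$ are $O(\log^2N/\operatorname{Im}u)$. Those with $l=1$ are at most

$$\frac C{N\operatorname{Im}u}\sum_j\frac{d_j^{-1}+\log N}{|u-i-\lambda_j|}.$$

If $\operatorname{Im}u\le\frac12$, the last denominator is bounded below. Otherwise $1/\operatorname{Im}u$ is bounded. In both cases we obtain (5.2). ∎

**Proposition 5.4.** *Among the eigenstates with $E_\mu\le E_0+\mathcal E$, those that are not low-lying states with $|\ell|+|s|\le2$ have total weight $\sum W_\mu=O(\mathcal E^3)$.*

*Proof.* All these eigenstates are of highest weight.

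*States with $\nu_\mu\notin\mathcal V$.* Let $\mathcal O$ be the upper half-plane with $I+i$ and $3i/2$ removed. We claim that there are a compact set in $\mathcal O$ and $c>0$ such that, for each of these states, the maximum of $|\tau_\mu/\tau^+_\lambda|$ on this set is at least $e^{cN}$. By (5.2) and the mean value inequality, their total weight is then exponentially small.

If the claim fails, there is a sequence of such states for which the subharmonic functions $\frac1N\log|\tau_\mu/\tau^+_\lambda|$ are at most $o(1)$, locally uniformly in $\mathcal O$. These functions vanish at $i/2$, and $\mathcal O$ is connected. By compactness and the maximum principle, they tend to $0$ in $L^1_{\rm loc}(\mathcal O)$.

Along a subsequence, $\nu_\mu$ converges vaguely to a measure $\nu$ of mass at most $D$. Set

$$U(u)=\int\log\Big|\frac{u-i-z}{u-z}\Big|\,d\nu(z),\qquad f(u)=-\mathfrak g(u)-U(u+i)-U(u).$$

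For the measure $\rho_{\rm in}dx$ we denote the first function by $U_0$, and the second one is $f_0$. Along a further subsequence, and almost everywhere in the upper half-plane,

$$\tfrac1N\log|\tau_\mu/a|\to U_0(u),\quad \tfrac1N\log|\tau^+_\mu/a|\to U(u),\quad \tfrac1N\log|\tau^-_\mu/a|\to-\mathfrak g(u)-U(u+i).$$

The relation (2.3) now has two consequences.

- If $f(u)<0$, then $\tau^+_\mu$ dominates $\tau^-_\mu$, so $U(u)=U_0(u)$.
- If $U(u+i)=U_0(u+i)$, the third limit is $U_0(u)+f_0(u)<U_0(u)$, so again $U(u)=U_0(u)$.

For almost every $u$, a telescopic sum gives

$$\sum_{k=0}^nf(u+ik)=-\log\Big|\frac{u+in+i/2}{u-i/2}\Big|+\int\log\frac{|u+in-z|\,|u+in+i-z|}{|u-i-z|\,|u-z|}\,d\nu(z).$$

This is at most $(2D-1)\log n+O(1)$. Since $D<\frac12$, we have $f(u+ik)<0$ for some $k$. Descending from this point, we find that $U=U_0$ almost everywhere in the upper half-plane.

Taking Laplacians, we see that the finite measure $\nu-\rho_{\rm in}dx$ is $i$-periodic on $\{\operatorname{Im}z>-1\}$. It therefore vanishes there, and everywhere by conjugation symmetry. As the total masses converge to $D$, the measures $\nu_\mu$ converge weakly to $\rho_{\rm in}dx$. This contradicts $\nu_\mu\notin\mathcal V$.

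*States with $|\ell|+|s|\ge3$.* By Proposition 4.1, the remaining states are low-lying. We apply (4.12) to $g(x)=\log|u-x|$ and integrate by parts. This gives

$$\log|\psi(\pm q+i\mathcal E)|=\beta_\pm\log\mathcal E+O(1+|\ell|),$$

whereas $\log|\psi|=O(1+|\ell|)$ at bounded points away from the real axis. Now

$$\frac{\tau_\mu(u)}{\tau^+_\lambda(u)}=\frac{\psi(u-i)}{\psi(u)}+\mathfrak a_\lambda(u)\frac{\psi(u+i)}{\psi(u)} .$$

At the four points $\pm q+i\mathcal E$ and $\pm q+i+i\mathcal E$, the last term is negligible, because $|\ell|\log N=o(N\mathcal E)$. At one of them, the first term is at least $\mathcal E^{-\beta}e^{-C(1+|\ell|)}$ in modulus, where

$$\beta=\max|\beta_\pm|=|\ell|\mathcal Z+\frac{|s|}{2\mathcal Z}.$$

Since $\mathcal Z>1/\sqrt2$, we have $\beta\ge2.1+c|\ell|$ when $|\ell|+|s|\ge3$. Hence $|\tau_\mu/\tau^+_\lambda|\ge\mathcal E^{-2.1}$ at that point. By (5.2), the total weight is $O(\mathcal E^{3.2}\log^2N)=O(\mathcal E^3)$. ∎

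## 6 Form factors of the low-lying states

In this section the states are low-lying with $|\ell|+|s|\le2$, and $\alpha=0$ if $s\ne0$. For $(\ell,s)\ne(0,0)$, Proposition 3.1(i) shows that $F_{\ell,s}$ takes no integer value on $I$. For $\ell=s=0$, we have $F_{\alpha,0}=\alpha Z$.

### 6.1 Determinant representation

For $s\in\{0,1\}$ we set

$$k_\kappa(x)=\frac1{x-i}-\frac\kappa{x+i},\qquad b(x)=\psi(x-i)-\kappa\psi(x+i),\qquad \Pi_{jk}=\frac{\operatorname{Res}_{\lambda_j}\psi}{b(\lambda_j)}\,k_\kappa(\lambda_j-\lambda_k),$$

$$\mathcal K=\frac{V(\lambda)V(\mu)}{\prod_{j,k}(\mu_k-\lambda_j)},\qquad \mathcal G_\mu=\det\Big[\delta_{jk}+\frac{K_1(\mu_j-\mu_k)}{N\xi'_\mu(\mu_k)}\Big],$$

and

$$\mathcal F=\frac{\mathcal K^2\,\prod_j4\sin^2\pi F(\lambda_j)}{\prod_j2\pi N\xi'_\lambda(\lambda_j)\,\prod_k2\pi N\xi'_\mu(\mu_k)}\;\frac{\det(1-\Pi)^2}{\mathcal G_\lambda\,\mathcal G_\mu}\;e^{-\frac12\Delta\otimes\Delta[\log(1+(x-x')^2)]}.\tag{6.1}$$

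For $s=-1$, we take the sines at the points $\mu_k$ and exchange $\lambda$ and $\mu$ in $\Pi$.

**Proposition 6.1.** *For $s=\pm1$, one has $W_\mu=4\sin^2(P/2)\,\mathcal F$. For $s=0$ and $\mu\ne\lambda$,*

$$W_\mu=\frac{4\sin^2(P/2)}{\pi^2}\oint_{|\alpha|=1/\log N}\frac{d\alpha}{2\pi i\,\alpha^3}\,\mathcal F(\alpha).\tag{6.2}$$

*Proof.* The case $s=-1$ is the adjoint of the case $s=1$. For $s\in\{0,1\}$ we use (2.4), with $z=\lambda$ if $s=0$ and $z=\lambda\cup\{i/2\}$ if $s=1$.

We replace the functions $g_j$ by another basis of their span. It consists of $\tilde g_k(u)=1/[\psi(u)(u-\lambda_k)]$, together with $\tilde g_0=1/\psi$ if $s=1$. The determinant of this change of basis is $\pm V(\lambda)/V(\mu)$. Since $\mathfrak a_\mu(\lambda_j)=-\psi(\lambda_j+i)/\psi(\lambda_j-i)$, we find

$$\mathcal M_{\lambda_j}(\tilde g_k)=\frac{1-e^{-2\pi iF(\lambda_j)}}{\operatorname{Res}_{\lambda_j}\psi}\,(\delta_{jk}-\Pi_{jk}),\qquad \mathcal M_{\lambda_j}(\tilde g_0)=0 .$$

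The determinant in (2.4) is therefore

$$\pm\,\mathcal K\,\prod_j\big(1-e^{-2\pi iF(\lambda_j)}\big)\,\det(1-\Pi)\,\Big[\frac1{\psi(i/2)}-\frac1{\psi(-i/2)}\Big]^s .$$

In particular, the apparent singularities of (6.1) are removable, and $\mathcal F$ is holomorphic in $\alpha$.

For real $\alpha$, the matrix $\Pi$ is real and $|a|=|d|$ at the roots. We divide by the norms given by (2.5). For $s=0$, this shows that $\mathcal F$ is the squared modulus of the normalized scalar product. For $s=1$, the claim follows from (2.2) and $\psi(i/2)/\psi(-i/2)=e^{iP}$.

For $s=0$, the eigenvalue equations and (2.2) give

$$\big[\tau^+_\mu(i/2)-\tau^+_\lambda(i/2)\big]\langle\mu|\lambda\rangle=(\kappa-1)\,\tau^+_\lambda(i/2)\,\langle\mu|\tfrac12(1-\sigma^z_1)|\lambda\rangle .$$

By orthogonality, $\mathcal F(\alpha)=O(\alpha^2)$. Hence $W_\mu=4\sin^2(P/2)\lim_{\alpha\to0}\mathcal F(\alpha)/(\pi\alpha)^2$, which is (6.2). ∎

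### 6.2 Uniform large-size behavior

For a partition $Y$, let $n(Y)$ be its number of diagonal boxes, and let

$$w_\beta(Y)=\prod_{\square\in Y}\frac{\beta+\operatorname{content}(\square)}{\operatorname{hook}(\square)} .$$

The number of particle-hole pairs of a state is $n=n(Y_+)+n(Y_-)$. For fixed partitions, the following behavior was found in [8, 9]. What we need is its uniformity.

**Proposition 6.2.** *Let $|\alpha|=1/\log N$ if $s=0$. Uniformly over the states considered,*

$$\mathcal F=\Big(\frac{2\pi}N\Big)^{\beta_+^2+\beta_-^2}w_{\beta_+}(Y_+)^2\,w_{\beta_-}(Y_-)^2\,\big[\mathcal S_s(\omega)+O(\mathcal E\log N)\big]\,e^{O(n\mathcal E\log N)} .\tag{6.3}$$

*The function $\mathcal S_s$ is holomorphic near $\omega=\ell$. It is the product of a function without zeros and of $\det(1-\Pi_{\omega,s})^2$, where $\Pi_{\omega,s}$ is defined in (6.5).*

*Proof.* We rewrite $\mathcal K$ in the coordinate $\eta$ of (4.11) and use the reflection formula for $\Gamma$. Let $\eta_k=k+F_k$ and $\varphi(x,x')=\frac{\xi_\lambda(x)-\xi_\lambda(x')}{x-x'}$. The first fraction in (6.1) becomes

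$$\frac{\mathcal D(J)^2}{(2\pi N)^{s^2}}\;\Theta\;e^{-\Delta\otimes\Delta[\log\varphi]}\prod_{k\in J}\frac{\xi'_\lambda(\mu_k)}{\xi'_\mu(\mu_k)},\qquad \mathcal D(J)=\frac{V(1,\dots,M)\,V\big((\eta_k)_{k\in J}\big)}{\prod_{k\in J}\Gamma(\eta_k)\,\Gamma(M+1-\eta_k)} .$$

Here $\Theta=\exp\big(-\Delta[\log(\pi^{-2}\sin^2\pi F)]\big)$ for $s\ge0$, and $\Theta=1$ for $s=-1$.

*Smooth factors.* By Proposition 4.2, all the exponentials of $\Delta$ have non-zero limits, with relative error $O(\mathcal E\log N)$. For $\ell=s=0$ we may divide $\sin\pi F$ by $\alpha$ in $\Theta$, since $\Delta(1)=0$.

The product of the ratios $\xi'_\lambda/\xi'_\mu=1+F'/(N\xi'_\mu)$ equals $\exp[F(q)-F(-q)+O(\mathcal E)]$. Riemann sums in the Fredholm series show that $\mathcal G_\lambda$ and $\mathcal G_\mu$ equal $\det_I(1+K_1)+O(\mathcal E)$.

Away from $I$, (4.12) gives $\psi=\psi_{\omega,s}\,(1+O(\mathcal E))$, where

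$$\psi_{\omega,s}(u)=(u-q)^s\exp\Big(-\int_I\frac{F_{\omega,s}(x)}{u-x}\,dx\Big).\tag{6.4}$$

The function $b(x)=\psi(x-i)(1-e^{-2\pi iF(x)})$ has no zero in a fixed neighborhood of $I$. Let $\mathcal C$ be a contour around $I$ in this neighborhood. Computing traces by residues, we see that $\det(1-\Pi)$ is the Fredholm determinant associated with the operator

$$f\longmapsto\frac1{b(x)}\oint_{\mathcal C}\frac{dy}{2\pi i}\,(\psi(y)-1)\,k_\kappa(x-y)\,f(y).\tag{6.5}$$

We define $\Pi_{\omega,s}$ by putting $\psi_{\omega,s}$ in place of $\psi$, or its inverse if $s=-1$. Both kernels are bounded on $\mathcal C\times\mathcal C$. This includes the case $\ell=s=0$, where $b$ and $\psi-1$ are both of order $\alpha$, and where the limiting kernel has a removable singularity at $\omega=0$. The two kernels differ by $O(\mathcal E\log N)$, and so do the determinants.

*The factor $\mathcal D(J_0)$.* With $k'=M'+1-k$, we have

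$$\mathcal D(J_0)=\frac{V(1,\dots,M)}{V(1,\dots,M')}\prod_{j<k}\Big(1+\frac{F_k-F_j}{k-j}\Big)\prod_k\frac{\Gamma(k)\,\Gamma(k')}{\Gamma(k+F_k)\,\Gamma(k'-F_k-s)} .$$

Let $\mathsf p_k=\Gamma'(k)/\Gamma(k)$ and $c_k(z)=\Gamma(k)e^{z\mathsf p_k}/\Gamma(k+z)$. For large $k$, $c_k(z)=\exp(-z^2/2k+O(k^{-2}))$. The difference quotients of $F_k$ are $O(1/N)$, and their sum is $\sum_kF_k(\mathsf p_k-\mathsf p_{k'})$. Hence

$$\mathcal D(J_0)=\Big[\frac{V(1,\dots,M)}{V(1,\dots,M')}\,e^{s\sum_k\mathsf p_k}\Big]\,e^{-\frac12\sum_{j<k}\big(\frac{F_k-F_j}{k-j}\big)^2+O(1/N)}\prod_kc_k(F_k)\,c_{k'}(-F_k-s).$$

By Stirling's formula, the bracket is a non-zero constant times $N^{s^2/2}(1+O(1/N))$. The double sum is a Riemann sum, which converges with error $O(\mathcal E)$.

In the last product, $F_k$ is a fixed smooth function of $k/N$ up to $O(\mathcal E)$. At the two ends, the arguments $F_k$ and $-F_k-s$ tend to $-\beta_-$ and $-\beta_+$ respectively. The product is thus a constant times $N^{-(\beta_+^2+\beta_-^2)/2}(1+O(\mathcal E\log N))$. This constant is holomorphic in $\omega$, and it is non-zero because $\beta_\pm$ are not positive integers.

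*The ratio $\mathcal D(J)/\mathcal D(J_0)$.* The logarithm of $V((\eta_k)_{k\in J})/V(J)$ is a sum over pairs of terms $\frac1N\chi(j/N,k/N)$, where $\chi$ has bounded derivatives. It therefore changes by $O(|Y|/N)=O(\mathcal E)$ from $J_0$ to $J$. The pairs with one point at each end couple the two partitions in $V(J)$ only through a factor $e^{O(\mathcal E^2)}$. The hook-content formula [26] then gives

$$\frac{V(J)}{V(J_0)}=w_{M'}(Y_+)\,w_{M'}(Y_-)\,e^{O(\mathcal E^2)} .$$

The Gamma functions change only at the $2n$ points of $J\triangle J_0$. At these points, $F_k=F_{\omega,s}(\pm q)+O(\mathcal E)$. Moreover $\Gamma'/\Gamma=O(\log N)$, because the arguments stay at distance $c/\log N$ from the integers. We may thus replace $F_k$ by its boundary value, at the cost of a factor $e^{O(n\mathcal E\log N)}$.

After this replacement, adding a box of content $j$ to $Y_\pm$ multiplies the product of the inverse Gamma functions by $-(\beta_\pm+j)/(M'+j+O(1))$. Therefore

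$$\mathcal D(J)=\pm\,\mathcal D(J_0)\,w_{\beta_+}(Y_+)\,w_{\beta_-}(Y_-)\,e^{O((n+1)\mathcal E\log N)} .$$

Collecting all the factors, we obtain (6.3). ∎

### 6.3 Non-vanishing of the amplitudes

**Proposition 6.3.** *One has $\mathcal S_1(0)=\mathcal S_{-1}(0)>0$ and $\mathcal S_0(0)=1$. The function $\mathcal S_0$ is even, and has a zero of order exactly two at $\omega=1$.*

*Proof.* The proof of Proposition 6.2 only uses that $\lambda$ is a state with $\ell=|Y|=0$ and $M=DN+O(1)$. Applying it in both orders to two such states with $M$ and $M+1$ roots, we get $\mathcal S_1(0)=\mathcal S_{-1}(0)\ge0$. The reflection of all the roots leaves (6.1) invariant, so $\mathcal S_0$ is even.

In the three cases below we collapse $\mathcal C$ onto $I$. The operator (6.5) becomes

$$\Pi f(x)=-\frac1{b(x)}\int_Ik_\kappa(x-y)f(y)\,d\mathsf m(y),\qquad d\mathsf m=\frac1\pi\operatorname{Im}\psi_{\omega,s}(y+i0)\,dy .$$

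Note that $k_1=2\pi iK_1$.

For $s=0$ and $\omega\to0$, we have $d\mathsf m\sim\omega Z\,dy$ and $b\sim2\pi i\omega Z$. So $\det(1-\Pi)$ tends to $\det_I(1+K_1)$, which cancels the Gaudin factors. All the other factors tend to $1$, and $\mathcal S_0(0)=1$.

For $s=1$ and $\omega=0$, we have $-1<F_{0,1}<0$. By (6.4), the measure $\mathsf m$ is positive and $\psi_{0,1}(u)=u+\mathrm{const}-\int d\mathsf m(y)/(u-y)$. Therefore

$$\Pi f(x)=\frac{\pi\int K_1(x-y)f(y)\,d\mathsf m(y)}{1+\pi\int K_1(x-y)\,d\mathsf m(y)} .$$

This is a strict contraction of $C(I)$, so $\mathcal S_1(0)\ne0$.

For $s=0$ and real $\omega$ near $1$, we have $0<F_{\omega,0}<1$. The measure $\mathsf m$ is positive and finite, and $\psi_{\omega,0}(u)=1-\int d\mathsf m(y)/(u-y)$. Hence

$$b(x)=1-\kappa-\int k_\kappa(x-y)\,d\mathsf m(y),\qquad \Pi1=1-\frac{1-\kappa}b .$$

At $\omega=1$, the operator $\Pi$ is a Markov operator with a strictly positive kernel. Its eigenvalue $1$ is algebraically simple, and the left eigenvector is a probability measure $\varpi_1$.

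Let $\Lambda(\omega)$ and $\varpi_\omega$ be the continuations of this eigenvalue and eigenvector, with $\varpi_\omega(1)=1$. Then $1-\Lambda(\omega)=(1-\kappa)\,\varpi_\omega(1/b)$. Since $ib>0$ at $\omega=1$, we have $\varpi_1(1/b)\ne0$. The determinant $\det(1-\Pi_{\omega,0})$ thus has a simple zero at $\omega=1$. ∎

We can now define the amplitudes:

$$\mathcal A=4\,\mathcal S_1(0),\qquad \mathcal B=\frac{2\sin^2k_F}{\pi^2}\,\mathcal S''_0(1).\tag{6.6}$$

By Propositions 6.1 and 6.2, applied to states with empty partitions,

$$\mathcal A=\lim_{N\to\infty}\Big(\frac N{2\pi}\Big)^{1/(2\mathcal Z^2)}W_{s=1,\,\ell=0},\qquad \mathcal B=\lim_{N\to\infty}\Big(\frac N{2\pi}\Big)^{2\mathcal Z^2}W_{s=0,\,\ell=1}.$$

These are the amplitudes predicted in [7, 9]. Both are positive by Proposition 6.3.

## 7 Infinite-size correlation functions at long distance

Let $\langle\cdot\rangle$ be the limit state of Proposition 5.2, and let $O(t)$ denote the Heisenberg evolution of $O$. The functions $\langle O(t)O'\rangle$ extend to bounded holomorphic functions in the lower half-plane.

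**Theorem 7.1.** *Let $0<h<8$, and let $\mathcal A,\mathcal B>0$ be given by (6.6). There are $c_0,C>0$ with the following property. For $m\in\mathbb Z$ and $\operatorname{Im}t\le0$, set $r=|m|+|\operatorname{Im}t|$. Then, as $r\to\infty$, uniformly for $|\operatorname{Re}t|\le c_0r$,*

$$\langle\sigma^\pm_m(t)\,\sigma^\mp_0\rangle=\frac{(-1)^m\mathcal A}{(m^2-v^2t^2)^{1/(4\mathcal Z^2)}}+O\Big(\frac{\log^Cr}{r^{1/(2\mathcal Z^2)+1}}\Big),\tag{7.1}$$

$$\langle\sigma^z_m(t)\,\sigma^z_0\rangle=(1-2D)^2+\frac{2\mathcal B\cos2k_Fm}{(m^2-v^2t^2)^{\mathcal Z^2}}-\frac{2\mathcal Z^2}{\pi^2}\,\frac{m^2+v^2t^2}{(m^2-v^2t^2)^2}+O\Big(\frac{\log^Cr}{r^{2\mathcal Z^2+1}}\Big).\tag{7.2}$$

*Proof.* We choose

$$N=2\lceil r^{60}\rceil,\qquad \mathsf T=\frac r{\log r},\qquad \mathcal E=\frac{\log^3r}r .$$

We write $\tilde O$ for an estimate up to a power of $\log r$. Since $\frac12<\mathcal Z^2<1$, an error $\tilde O(r^{-3})$ is admissible in both formulas. Let $f(t)=\langle\sigma^\dagger_m(t)\,\sigma_0\rangle_N$ be the finite-volume correlation function, and let $f^{\rm as}(t)$ be the explicit part of (7.1) or (7.2).

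*Reduction to finite volume.* Let $t$ be real with $|t|\le r^4$. By the Lieb–Robinson bound [28], $\sigma^\dagger_m(t)\sigma_0$ is exponentially close in norm to an operator on $Cr^4$ sites, which is the same for the finite and the infinite chain. By Proposition 5.2, the two correlation functions then differ by $O(r^{48}/N)$. Both are bounded in the lower half-plane. By Poisson's formula, they differ by $O(r^{-3})$ for $\operatorname{Im}t\le0$, $|t|\le Cr$. It is therefore enough to study $f$.

*Summation of the form factors.* Suppose that $\operatorname{Im}t\le-\mathsf T/2$ and $|t|\le Cr$. We have

$$f(t)=\sum_\mu W_\mu\,e^{imP-it(E_\mu-E_0)} .$$

The states with $E_\mu-E_0>\mathcal E$ contribute at most $e^{-(\log r)^2/2}$. By Proposition 5.4, we may thus restrict the sum to the low-lying states with $|\ell|+|s|\le2$, with an error $\tilde O(r^{-3})$. For $s=0$, the ground state contributes $(1-2D)^2+O(1/N)$.

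Let $z_\pm=e^{2\pi i(\pm m-vt)/N}$. By (4.9) and (4.10),

$$e^{imP-it(E_\mu-E_0)}=(-1)^{sm}\,e^{2i\ell k_Fm}\,z_+^{|Y_+|}z_-^{|Y_-|}\,\big(1+\tilde O(r^{-1})\big).$$

The number $w_\beta(Y)$ is the Schur function of $Y$ with all power sums equal to $\beta$. Cauchy's identity [26] therefore gives

$$\sum_Yw_\beta(Y)\,w_{\beta'}(Y)\,z^{|Y|}=(1-z)^{-\beta\beta'},\qquad|z|<1 .\tag{7.3}$$

To control the remainders we use the determinantal form of these weights [27]. For $0<z<1$, let $\mathsf K_{ab}=w_\beta(Y)z^{|Y|/2}$, where $Y$ is the hook with arm $a$ and leg $b$. Giambelli's formula and the Cauchy–Binet formula give, for $x\ge1$,

$$\sum_Yx^{n(Y)}|w_\beta(Y)|^2z^{|Y|}=\det(1+x\mathsf K\mathsf K^*)\le\det(1+\mathsf K\mathsf K^*)^x=(1-z)^{-x|\beta|^2}.\tag{7.4}$$

Consider the sum of $\mathcal F\,e^{imP-it(E_\mu-E_0)}$ over a class $(\ell,s)$. In each term, the error coming from (6.3) and from the phase is at most $C(e^{(n+1)\zeta}-1)$ times the modulus of the explicit factors other than $\mathcal S_s$, with $\zeta=\tilde O(r^{-1})$. We apply (7.4) with $x=e^\zeta$, and subtract its value at $x=1$, where it is an equality. Since $1-|z_\pm|\ge c\mathsf T/N$, the moduli of the errors add up to $\tilde O(r^{-\vartheta-1})$, where

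$$\vartheta=2\ell^2\mathcal Z^2+\frac{s^2}{2\mathcal Z^2}.$$

In the same way, the moduli of the terms add up to $\tilde O(r^{-\vartheta})$.

The main term can be extended to all partitions, since (7.3) at $|z_\pm|^{1/2}$ bounds the added part by $e^{-c\log^2r}$. By (7.3), it equals

$$(-1)^{sm}\,e^{2i\ell k_Fm}\,\mathcal S_s(\omega)\,[i(vt-m)]^{-\beta_+^2}\,[i(vt+m)]^{-\beta_-^2}\,\big(1+O(r/N)\big).\tag{7.5}$$

It remains to include the factor $4\sin^2(P/2)$ of Proposition 6.1 and, for $s=0$, the integral over $\alpha$. This integral multiplies the errors by $O(\log^2N)$ only. There are four cases.

- If $|\ell|+|s|=2$, then $\vartheta$ equals $2\mathcal Z^2+1/(2\mathcal Z^2)$ or $8\mathcal Z^2$. The class is absorbed in the remainder of (7.1) or (7.2) respectively.
- If $s=\pm1$ and $\ell=0$, then $4\sin^2(P/2)=4+O(\mathcal E)$. We obtain the main term of (7.1).
- If $s=0$ and $\ell=\pm1$, then $4\sin^2(P/2)=4\sin^2k_F+O(\mathcal E)$. Since $\mathcal S_0$ has a double zero, the residue at $\alpha=0$ gives the oscillating term of (7.2).
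- If $s=\ell=0$, then $4\sin^2(P/2)=O(\mathcal E^2)$, so the errors are $\tilde O(r^{-3})$. On the main term, this factor acts as minus the second lattice difference in $m$. Since $\mathcal S_0(0)=1$, the residue of (7.5) in (6.2) is a constant minus $\mathcal Z^2\log(m^2-v^2t^2)$. This gives the third term of (7.2).

This proves the theorem when $\operatorname{Im}t\le-\mathsf T/2$.

*Return to real times.* Let $-\mathsf T/2<\operatorname{Im}t_0<0$ and $|\operatorname{Re}t_0|\le c_0r$, so that $|m|\ge r/2$. The case of real $t_0$ will follow by continuity.

Consider $\tilde f(t)=\langle\sigma_0\,\sigma^\dagger_m(t)\rangle_N=\langle\sigma_{-m}(-t)\,\sigma^\dagger_0\rangle_N$. It is bounded in the upper half-plane. Since $\mathcal S_1(0)=\mathcal S_{-1}(0)$, the previous step approximates it by the same function $f^{\rm as}$ for $\operatorname{Im}t\ge\mathsf T/2$, $|t|\le Cr$. With

$$\chi(t)=\frac{e^{-(t-t_0)^2/\mathsf T^2}}{2\pi i\,(t-t_0)},$$

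Cauchy's theorem gives

$$f(t_0)=\int_{\mathbb R-i\mathsf T}f\chi\,dt-\int_{\mathbb R+i\mathsf T}\tilde f\chi\,dt-\int_{\mathbb R}(f-\tilde f)\chi\,dt .$$

The parts with $|\operatorname{Re}t|\ge2c_0r$ are $O(e^{-c\log^2r})$, because of the Gaussian factor. On the real axis, $f-\tilde f$ and its derivative are mean values of commutators of operators at distance of order $r$. For small $c_0$, the Lieb–Robinson bound makes them $O(e^{-cr})$ when $|t|\le2c_0r$. The last integral is therefore negligible.

In the first two integrals, $\int|\chi|$ is bounded. We may thus replace $f$ and $\tilde f$ by $f^{\rm as}$ within the stated errors. For small $c_0$, $f^{\rm as}$ is holomorphic and bounded in the rectangle $|\operatorname{Re}t|\le2c_0r$, $|\operatorname{Im}t|\le\mathsf T$. The vertical sides of this rectangle contribute $O(e^{-c\log^2r})$. By Cauchy's formula, the two integrals therefore give $f^{\rm as}(t_0)$. ∎

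## 8 Conclusion

We have derived the long-distance behavior of the two spin-spin correlation functions of the XXX chain from its Hamiltonian, throughout the partially magnetized phase. The exponents, the amplitudes and the dependence on the Fermi velocity are those predicted by Luttinger liquid theory and by the form factor approach.

Three situations are not covered. At zero field the Fermi zone is infinite, and our estimates are not uniform in this limit. At real times outside the cone of Theorem 7.1, states of finite energy, including bound states, are expected to contribute. Finally, for the anisotropic chain with $|\Delta|<1$, the first part of Proposition 5.4 needs another argument, since the spectral parameter then lives on a cylinder. We expect the other steps to extend to that case.
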